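\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[thm]
\numberwithin{equation}{thm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Sq}{\mathrm{Sq}}

\title{The dimension range for weak algebraic approximation of submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a compact submanifold of codimension $c$ in a nonsingular real algebraic variety of dimension $n<3c$ can be approximated by nonsingular loci of algebraic subsets if and only if its bordism class is algebraic. The bound is optimal for even $c$, and without a bound the statement fails for every $c\geq 2$, even if the normal bundle is trivial. It follows that four conjectures stated by Kucharz and Kurdyka, on submanifolds and on continuous rational maps into spheres, are false in general and true for $n<3c$.
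\end{abstract}
\maketitle

\section{Introduction}
Manifolds are assumed smooth and of pure dimension, and may be disconnected. The letter $X$ stands for a smooth projective variety over $\R$ of dimension $n$.

Since the work of Nash \cite{Nash} and Tognoli \cite{Tognoli} it has been asked when a compact submanifold $M\subset X(\R)$ can be made algebraic by a small isotopy. Call a compact submanifold of $X(\R)$ a \emph{nonsingular locus} if it is the set of real points of a smooth Zariski locally closed subvariety of $X$. One says that $M$ admits a \emph{weak algebraic approximation} if the inclusion of $M$ is a $\mathcal C^\infty$-limit of embeddings whose images are nonsingular loci. A necessary condition is that the unoriented bordism class of $M$ in $X(\R)$ be \emph{algebraic}, that is, represented by $Y(\R)\to X(\R)$ for some morphism from a smooth projective variety $Y$. Akbulut and King showed that this condition suffices if the ambient space has a Euclidean factor of a suitable kind:

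\begin{thm}[{\cite[Theorems A and F]{AK92}}]\label{thm:AK}
Every compact submanifold of $\R^n$ admits a weak algebraic approximation. If the bordism class of $M\subset X(\R)$ is algebraic, then $M\times\{0\}$ admits a weak algebraic approximation in $X(\R)\times\R$.
\end{thm}

The assertion that the factor $\R$ is superfluous is the \emph{Approximation Conjecture}, as formulated by Kucharz and Kurdyka \cite{KK}. Their Conjecture B($c$) is the special case in which $M$ has codimension $c$ and trivial normal bundle. For $c=1$ both are classical \cite[Section 12.4]{BCR}. In higher codimension the best general result is due to Benoist:

\begin{thm}[{\cite{Benoist}}]\label{thm:Benoist}
Let $M\subset X(\R)$ be a compact submanifold of codimension $c$ whose bordism class is algebraic. If $n<2c$, then $M$ can be approximated by the real loci of closed subvarieties of $X$ which are smooth at all their real points.
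\end{thm}

Benoist also proved that this conclusion can fail for $n=2c$. His examples show that real singular points may be unavoidable. A weak approximation is allowed to have such points, as long as they stay off the approximating manifold, so this does not decide the conjectures. We prove them in a larger range:

\begin{thm}\label{thm:positive}
Let $M\subset X(\R)$ be a compact submanifold of codimension $c$, where $n<3c$. Then $M$ admits a weak algebraic approximation if and only if its bordism class is algebraic.
\end{thm}
\begin{rem}
The hypothesis reads $\dim M<2n/3$, which is essentially the range obtained by Ivanov \cite{Ivanov} for submanifolds of $\R^n$. The theorem extends to noncompact ambient varieties by passing to a smooth compactification.
\end{rem}

Theorem \ref{thm:positive} comes from a general position statement valid in all dimensions. For a morphism $f:Y\to X$ consider the semialgebraic sets
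\begin{align*}
J(f)&:=\{y\in Y(\C)\setminus Y(\R): f(y)\in X(\R)\},\\
B(f)&:=\{y\in J(f): f(y)\in f(Y(\R))\}.
\end{align*}
Their dimensions are real dimensions, and a set of negative dimension is empty.

\begin{thm}\label{thm:moving}
Let $M\subset X(\R)$ be a compact submanifold of codimension $c\geq1$ whose bordism class is algebraic. Then there are a smooth projective variety $Y$ of dimension $n-c$, a morphism $f:Y\to X$ and a diffeomorphism $\varphi:M\to Y(\R)$ such that:
\begin{enumerate}
\item $f\circ\varphi$ is as close to the inclusion as we wish in the $\mathcal C^\infty$-topology,
\item $\dim J(f)\leq n-2c$ and $\dim B(f)\leq n-3c$.
\end{enumerate}
\end{thm}
\begin{proof}[Proof that Theorem \ref{thm:moving} implies Theorem \ref{thm:positive}]
Necessity is recalled in Section \ref{sec:var}. For sufficiency, choose $f\circ\varphi$ close enough to the inclusion to be an embedding. Since $n<3c$, the set $B(f)$ is empty, and $f(Y(\R))$ is a nonsingular locus by Lemma \ref{lem:image} below.
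\end{proof}

The same paper \cite{KK} contains two conjectures on maps into spheres. A continuous map $f:X(\R)\to S^c$ is \emph{continuous rational} if it is regular on a dense Zariski open set. Let $P(f)$ be the complement of the largest such set. The map is \emph{nice} if moreover $f(P(f))\neq S^c$. Let $s_c$ generate $H^c(S^c;\Z/2)$. Conjecture A asserts the equivalence of six conditions on a continuous map $h:X(\R)\to S^c$. The strongest is that $h$ is a uniform limit of nice maps, and the next is that $h$ is homotopic to a nice map. The weakest is that $h^*s_c$ is a sum of classes dual to nonsingular loci with trivial normal bundle. Conjecture C asserts that every continuous rational map is a uniform limit of nice ones.

Conjecture C was known for $c=1$ and for $n\leq c+1$, see \cite{KK}. Kucharz \cite[Theorem 1.9]{Ku24} proved Conjecture A for $n<2c$ and asked whether this restriction is needed. Both conjectures hold for $n<3c$:

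\begin{cor}\label{cor:maps}
Assume that $n<3c$. For a continuous map $h:X(\R)\to S^c$ the following conditions are equivalent:
\begin{enumerate}
\item $h$ is a uniform limit of nice maps,
\item $h$ is homotopic to a continuous rational map,
\item the class $h^*s_c$ is algebraic.
\end{enumerate}
\end{cor}
\begin{proof}
Clearly (1) implies (2). If $f$ is continuous rational, there is a birational morphism $\pi$ from a smooth projective variety to $X$ such that $f\circ\pi$ is regular. Then $f^*s_c=\pi_*(f\circ\pi)^*s_c$ is algebraic, so (2) implies (3).

Assume (3). We may take $h$ smooth. A regular fibre $M$ of $h$ has trivial normal bundle. Hence the pushforward to $X(\R)$ of a monomial in the Stiefel--Whitney classes of $M$ is the product of $h^*s_c$ with the same monomial for $X(\R)$, and this product is algebraic. Now apply Lemma \ref{lem:IS}, Theorem \ref{thm:positive} and Theorem \ref{thm:Kucharz}.
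\end{proof}

Our second main result shows that a bound on $n$ is necessary.

\begin{thm}\label{thm:counter}
Let $c\geq2$. Let $n\geq 3c$ if $c$ is even, and $n\geq 3c+2$ if $c$ is odd. Then there are a smooth projective variety $X$ over $\R$ of dimension $n$ and a smooth map $h:X(\R)\to S^c$ such that:
\begin{enumerate}
\item every regular fibre of $h$ has algebraic bordism class, but none is isotopic to a nonsingular locus,
\item $h$ is homotopic to a nice map, but is not a uniform limit of nice maps.
\end{enumerate}
\end{thm}

\begin{cor}
The Approximation Conjecture and Conjectures A, B($c$) and C of \cite{KK} are false for every $c\geq2$. For even $c$, each of them holds for all varieties of dimension $n$ if and only if $n<3c$.
\end{cor}
\begin{proof}
Regular fibres have trivial normal bundle, so only the failure of Conjecture C needs an argument. A smooth map homotopic to a nice map is a uniform limit of continuous rational maps \cite[Corollary 1.5]{Ku24}. If all of these were limits of nice maps, so would be the map $h$ of Theorem \ref{thm:counter}.
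\end{proof}

For odd $c\geq3$ our results leave the two dimensions $n=3c$ and $n=3c+1$ undecided.

\section{Preliminaries}
\subsection{Varieties and nonsingular loci}\label{sec:var}
A variety is a reduced quasi-projective scheme over $\R$, and morphisms and subvarieties are defined over $\R$ unless we say otherwise. Smooth varieties are equidimensional. By \cite{Hir64}, every compact nonsingular real algebraic variety in the sense of \cite{BCR} is the real locus of a smooth projective variety. Our nonsingular loci are the compact nonsingular Zariski locally closed subvarieties of \cite{KK}.

Let $M$ be a nonsingular locus, and let $Z\subset X$ be the closure of the corresponding smooth subvariety. Then $M$ is compact and dense in $Z^\sm(\R)$, so $M=Z^\sm(\R)$. For the same reason $M$ is the whole real locus of any resolution of $Z$ which is an isomorphism over $Z^\sm$. Thus the bordism class of $M$ is algebraic.

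We use the standard facts that the algebraic classes in $H^*(X(\R);\Z/2)$ form a ring containing the Stiefel--Whitney classes of $X(\R)$, and that they are preserved by pullbacks and pushforwards along morphisms \cite[Chapters 11 and 12]{BCR}.

The next lemma is a variant of \cite[Lemma 10]{AK92}.
\begin{lem}\label{lem:image}
Let $f:Y\to X$ be a morphism from a smooth projective variety which embeds $Y(\R)$ as a manifold. If $B(f)=\emptyset$, then $f(Y(\R))$ is a nonsingular locus.
\end{lem}
\begin{proof}
The scheme-theoretic fibre of $f$ over any point of $f(Y(\R))$ is a single reduced real point. As $f$ is proper, it is finite over a neighbourhood of that point. By Nakayama's lemma it is a closed immersion over a Zariski open set $U\supset f(Y(\R))$. Then $f(Y)\cap U$ is smooth, with real locus $f(Y(\R))$.
\end{proof}

\subsection{Approximation and general position}
Let $Z\subset\PP^N$ be a smooth projective variety and $Y\subset Z$ a closed subvariety with ideal sheaf $\II_Y$. Put $q:=x_0^2+\dots+x_N^2$. We say that a smooth map $u:Z(\R)\to\R^r$ \emph{lies in the ideal of $Y$} if its components are locally combinations of local equations of $Y$ with smooth coefficients. For smooth $Y$ this just means that $u$ vanishes on $Y(\R)$.

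\begin{lem}\label{lem:weierstrass}
Let $u:Z(\R)\to\R^r$ lie in the ideal of $Y$ and be transverse to $0$. For every large $m$ there is a nonempty Euclidean open set of $s\in H^0(Z,\II_Y(2m))^r$ with the following property. The map $u_s:=s/q^m$ is transverse to $0$, and there is a diffeomorphism $u^{-1}(0)\to u_s^{-1}(0)$ which is the identity on $Y(\R)$ and lies in a prescribed neighbourhood of the inclusion.
\end{lem}
\begin{proof}
Let sections $F_j$ generate $\II_Y(2m_0)$. A partition of unity gives $u=\sum_j a_jF_j/q^{m_0}$ with smooth maps $a_j:Z(\R)\to\R^r$. By the Weierstrass theorem with derivatives, the $a_j$ can be approximated by quotients of forms of degree $2(m-m_0)$ by $q^{m-m_0}$. So $u_s$ is close to $u$ for all $s$ in a nonempty open set. Such a map $u_s$ is transverse to $0$, and a tubular retraction maps $u_s^{-1}(0)$ diffeomorphically onto $u^{-1}(0)$. The inverse of this diffeomorphism fixes the common zeros.
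\end{proof}

\begin{obs}\label{obs:count}
Let $V$ be a finite-dimensional real vector space, $T$ a semialgebraic set, and $I\subset V\times T$ a semialgebraic set whose fibres over $T$ are linear subspaces of codimension $l$. Then $\dim I_s\leq\dim T-l$ for all $s$ in a dense open subset of $V$.
\end{obs}
\begin{proof}
We have $\dim I\leq\dim V+\dim T-l$. Apply semialgebraic triviality \cite[Theorem 9.3.2]{BCR} to the projection $I\to V$.
\end{proof}

\subsection{Preliminary results}
We need the relative Nash--Tognoli theorem, a Lefschetz theorem, and a criterion of Kucharz.

\begin{thm}[{\cite[Proposition 4.1]{BT}, \cite[Proposition 0.2]{AK81}}]\label{thm:relNT}
If the bordism class of a compact submanifold $M\subset X(\R)$ is algebraic, then there are a smooth projective variety $Y$ of dimension $\dim M$, a morphism $f:Y\to X$ and a diffeomorphism $\varphi:M\to Y(\R)$ with $f\circ\varphi$ arbitrarily close to the inclusion.
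\end{thm}

\begin{thm}[{\cite[Part II, Section 1.2]{GM}}]\label{thm:GM}
Let $U$ be a smooth connected locally closed subvariety of a complex projective space and $\Lambda$ a general linear subspace of codimension $r$. Then the pair $(U,U\cap\Lambda)$ is $(\dim U-r)$-connected.
\end{thm}

\begin{thm}[{\cite[Theorem 1.2]{Ku14}}]\label{thm:Kucharz}
If some regular fibre of a smooth map $h:X(\R)\to S^c$ admits a weak algebraic approximation, then $h$ is a uniform limit of nice maps.
\end{thm}

The last result, used only for Corollary \ref{cor:maps}, is due to Ischebeck and Sch\"ulting \cite{IS}. We include the short proof.

\begin{lem}\label{lem:IS}
Let $\varphi:M\to X(\R)$ be a continuous map from a compact manifold. If $\varphi_*(w\cap[M])$ is algebraic for every monomial $w$ in the Stiefel--Whitney classes of $M$, then the bordism class of $\varphi$ is algebraic.
\end{lem}
\begin{proof}
The bordism classes satisfying the hypothesis form a group containing the algebraic ones. Extend a homogeneous basis of the algebraic part of $H_*(X(\R);\Z/2)$ to a homogeneous basis of the whole. Represent its members by maps $V_i\to X(\R)$ from compact manifolds, using morphisms for the algebraic members. By \cite[Section 17]{CF}, the class of $\varphi$ is a sum of classes $P_i\times V_i\to X(\R)$, and the compact manifolds $P_i$ can be taken algebraic by \cite{Tognoli}. Discard the terms in which $V_i$ represents an algebraic member or $P_i$ bounds. Suppose some terms remain, and let $l$ be the least value of $\dim P_i$ among them. Choose $w$ of degree $l$ with $w[P_i]\neq0$ for one of them. On the remaining sum, $w$ gives the class $\sum_{\dim P_i=l}w[P_i]\,[V_i]$, which is not algebraic. This is a contradiction.
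\end{proof}

\section{Proof of Theorem \ref{thm:moving}}
The task is to move non-real points of $Y$ off the real locus of $X$. In Theorem \ref{thm:AK} this is done by adding a polynomial to one coordinate, but a morphism to an arbitrary $X$ may have no deformations at all. We therefore change $Y$ by linkage, a method introduced in smoothing problems by Hironaka \cite{Hir68} and used by Benoist to prove Theorem \ref{thm:Benoist}. Our links differ from theirs in two ways. The residual variety is taken in a blow-up, where it is a smooth complete intersection (compare \cite{KV}). Also, the normal bundles are arranged to be trivial over the real points, so the real loci of linked varieties are disjoint. No singular varieties then occur, and no restriction on $n$ is needed.

Put $d:=n-c$. A \emph{configuration} consists of:
\begin{itemize}
\item a smooth morphism $\pi:Z\to X$, where $Z$ is a smooth projective variety of dimension $d+r$ with $r\geq1$,
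\item a morphism $g:Y\to Z$ from a smooth projective variety of dimension $d$, which embeds $Y(\R)$ as a manifold,
\item a smooth map $u:Z(\R)\to\R^r$ transverse to $0$ and vanishing on $g(Y(\R))$.
\end{itemize}
Then $u^{-1}(0)=g(Y(\R))\sqcup R$ for a compact $d$-dimensional manifold $R$, possibly empty. We call $f:=\pi\circ g$ the morphism of the configuration. We call $f:Y(\R)\to X(\R)$ its \emph{algebraic side} and $\pi:R\to X(\R)$ its \emph{residual side}. Sides are considered up to diffeomorphisms of their domains.

\begin{lem}\label{lem:start}
Every morphism $f:Y\to X$ from a smooth projective variety of dimension $d$ is the morphism of a configuration.
\end{lem}
\begin{proof}
Choose a surjection $\OO_Y(-2a)^r\to f^*T_X$ and let $\mathcal K$ be its kernel. Let $P\to Y$ be the projective completion of the vector bundle $\mathcal K$, with zero section $o$. Put $Z:=X\times P$ and $g:=(f,o)$, and let $\pi$ be the projection. The normal bundle of the closed immersion $g$ is an extension of $\mathcal K$ by $f^*T_X$. Extensions of smooth real vector bundles split, so over $Y(\R)$ it is isomorphic to $\OO_Y(-2a)^r$, which is trivial there. Hence near $g(Y(\R))$ there is a submersion to $\R^r$ with zero set $g(Y(\R))$. Extend its germ to a map $u$ on $Z(\R)$, and make $u$ transverse to $0$ by a perturbation away from $g(Y(\R))$.
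\end{proof}

\begin{lem}\label{lem:closed}
Every configuration can be replaced by one with the same morphism and the same residual side, in which $g$ is a closed immersion.
\end{lem}
\begin{proof}
Choose a closed immersion $j:Y\to\PP^k$ with $j(Y(\R))\subset\R^k$, for instance a Veronese embedding with $q$ as one of the coordinates. Choose a smooth map $\psi:Z(\R)\to\R^k$ with $\psi\circ g=j$ on $Y(\R)$, and a number $A>\max|\psi|$. Let $\chi_1,\chi_2$ be smooth compactly supported functions on $\R^k$ such that $\chi_1(w)=1$ for $|w|\leq A$, $\chi_1(w)=0$ for $|w|\geq A+1$, and $\chi_2(w)=1$ for $|w|\leq A+1$. With $e_1$ the first basis vector of $\R^r$, put
\[
u'(z,w):=\Big(\chi_1(w)u(z)+(1-\chi_1(w))e_1,\ \chi_2(w)(w-\psi(z))\Big)\in\R^r\times\R^k.
\]
This map equals $(e_1,0)$ for large $|w|$, so it extends to $Z(\R)\times\PP^k(\R)$. It has no zeros with $|w|\geq A+1$. At any other zero we have $w=\psi(z)$, hence $|w|<A$, and near such a point $u'=(u,w-\psi)$. So $u'$ is transverse to $0$ and its zero set is the graph of $\psi$ over $u^{-1}(0)$. Replace $Z,g,u$ by $Z\times\PP^k$, $(g,j)$, $u'$.
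\end{proof}

The main step exchanges the two sides and lowers the dimension of $J$.

\begin{lem}\label{lem:link}
Consider a configuration with morphism $f$, and put
\[
\delta:=\max\big(n-2c,\ \dim J(f)-2\big).
\]
There is a new configuration, with morphism $f'$, such that:
\begin{enumerate}
\item its residual side is the old algebraic side,
\item its algebraic side is arbitrarily close to the old residual side,
\item $\dim J(f')\leq\delta$ and $\dim B(f')\leq\delta-c$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{lem:closed} we may assume that $Y$ is a closed subvariety of $Z$, of codimension $r$. Let $\beta:\widehat Z\to Z$ be the blow-up along $Y$ and $E$ its exceptional divisor. Choose $m_0$ such that $\II_Y(2m_0)$ is globally generated, take a large $m>m_0$, and put $V:=H^0(Z,\II_Y(2m))$. We view $V$ as a space of sections of
\[
\mathcal L:=\beta^*\OO_Z(2m)\otimes\OO(-E),
\]
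and as such it has no base points. Moreover, the complexification of $V$ takes arbitrary values at any three complex points of $\widehat Z$ with distinct images in $Z$. Indeed, one can multiply a section of $\II_Y(2m_0)$ by a form of degree $2(m-m_0)\geq2$ vanishing at exactly two of the images. Applying this to $z,\bar z,y$ and taking real parts, we find that the evaluation map
\begin{equation}\label{eq:eval}
V\to\mathcal L_z\oplus\mathcal L_y(\R)\cong\C\oplus\R
\end{equation}
is onto whenever $\beta(z)$ is not real and $y$ is real.

Let $s\in V^r$ be a general member of the open set given by Lemma \ref{lem:weierstrass}. Thus $u_s^{-1}(0)=Y(\R)\sqcup R'$, where $R'$ is a small perturbation of $R$. Let $Y'\subset\widehat Z$ be the zero scheme of $s$, viewed as a section of $\mathcal L^{\oplus r}$. By Bertini's theorem $Y'$ is smooth of dimension $d$. Put $g':=\beta|_{Y'}$ and $f':=\pi\circ g'$.

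The fibre of $E$ over a point $y\in Y(\R)$ is the projectivised normal space of $Y$. On it, $s$ is given by the normal derivative of $u_s$ at $y$. This is an invertible real matrix, hence also invertible over $\C$. So $Y'$ has no complex points over $Y(\R)$. Since $\beta$ is an isomorphism off $E$, it follows that $g'$ maps $Y'(\R)$ diffeomorphically onto $R'$ and maps non-real points to non-real points. Therefore $(\pi,g',u_s)$ is a configuration satisfying (1) and (2), and $J(f')$ is the set of zeros of $s$ in
\[
T:=\{z\in\widehat Z(\C):\beta(z)\notin Z(\R),\ \pi\beta(z)\in X(\R)\}.
\]

The fibres of $\pi$ have dimension $r-c$, so
\[
\dim (T\setminus E)\leq n+2(r-c).
\]
The set $T\cap E$ is fibred over $J(f)$ in complex projective spaces of dimension $r-1$, so
\[
\dim (T\cap E)\leq\dim J(f)+2(r-1).
\]
Hence $\dim T\leq\delta+2r$. By \eqref{eq:eval}, vanishing at a point of $T$ imposes $2r$ real linear conditions on $s$. Observation \ref{obs:count} gives $\dim J(f')\leq\delta$ for general $s$.

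Next consider
\[
T':=\{(y,z)\in(Z(\R)\setminus Y(\R))\times T:\pi(y)=\pi\beta(z)\}.
\]
We have $\dim T'\leq\dim T+r-c\leq\delta-c+3r$. By \eqref{eq:eval}, vanishing at both $y$ and $z$ imposes $3r$ conditions on $s$. So for general $s$ the pairs $(y,z)\in T'$ at which this happens form a set of dimension at most $\delta-c$. Its projection to $T$ is $B(f')$, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moving}]
Theorem \ref{thm:relNT} and Lemma \ref{lem:start} give a configuration whose algebraic side approximates the inclusion of $M$. Its morphism $f_0$ trivially satisfies $\dim J(f_0)\leq2d$. Apply Lemma \ref{lem:link} repeatedly. After $l\geq1$ steps we obtain a morphism $f_l$ with
\[
\dim J(f_l)\leq\delta_l,\qquad \dim B(f_l)\leq\delta_l-c,\qquad \delta_l:=\max(n-2c,\,2d-2l).
\]
If $l$ is even, the algebraic side is an arbitrarily small perturbation of the original one. Taking $l=2n$ gives $\delta_l=n-2c$, as required.
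\end{proof}

\section{Proof of Theorem \ref{thm:counter}}
We first build a variety $Y$ with two conjugate branches crossing along a real subvariety, and then a generic $X$ containing $Y$. This $X$ has so little cohomology that any other subvariety with the same real homology class must have similar crossings. The use of complex cycle classes restricted to the real locus goes back to \cite{BBK}, and unavoidable real singular points appear in \cite{Ku04,Benoist}. For other obstructions drawn from Steenrod squares and Lefschetz-type theorems, see \cite{AK93,KvH}.

Put $(e,\tau):=(0,2)$ if $c$ is even and $(e,\tau):=(2,4)$ if $c$ is odd. Put $d:=n-c$ and $k:=n-2c-e$, so that the hypothesis reads $k\geq c$. The (co)homology of a variety means that of its complex points, and $\sigma$ denotes complex conjugation.

Let $Q_j\subset\PP^{j+1}$ be the smooth quadric with real locus $S^j$. We define varieties $W$ and $\Delta$, of dimensions $d$ and $d-c$, and a closed immersion $\iota:\Delta_\C\to W_\C$ of complex varieties.

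\emph{For even $c$}, choose a non-real point $a\in Q_c(\C)$ and put
\[
W:=Q_c\times Q_k,\qquad\Delta:=Q_k,\qquad\iota(t):=(a,t).
\]

\emph{For odd $c$}, identify $(Q_2)_\C$ with $\PP^1\times\PP^1$. Let $\gamma_1$ parametrise a general complex plane section of $Q_c$. This conic is disjoint from its conjugate, because $c\geq3$. Let $\gamma_2$ parametrise a smooth rational curve of bidegree $(1,3)$ in $(Q_2)_\C$. Put
\[
W:=Q_c\times Q_2\times Q_k,\qquad\Delta:=Q_2\times Q_k,\qquad
\iota(s_1,s_2,t):=(\gamma_1(s_1),\gamma_2(s_2),t).
\]

In both cases the image $D$ of $\iota$ is disjoint from $\sigma(D)$, and $\Delta(\R)=S\times S^k$, where $S$ is a point or $S^2$ respectively. Fix $t_0\in S^k$ and put
\[
b:=\iota_*[S\times t_0]+(-1)^c\sigma_*\iota_*[S\times t_0]\in H_e(W;\Z).
\]
Let $\kappa\in H^e(W;\Z)$ be $1$ for even $c$ and $c_1(W)$ for odd $c$. Let $\mathcal N$ be the restriction to $\Delta(\R)$ of the normal bundle of $\iota$. It has complex rank $c$.

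\begin{lem}\label{lem:numbers}
The class $b$ is divisible by $\tau$, and $\langle\kappa,b\rangle$ is an odd multiple of $\tau$. As a real vector bundle, $\mathcal N$ is trivial.
\end{lem}
\begin{proof}
This is clear for even $c$, so let $c$ be odd. The sphere $Q_2(\R)$ is the graph of an antiholomorphic automorphism of $\PP^1(\C)$. With a suitable orientation we get $\iota_*[S\times t_0]=[\gamma_1]-[\gamma_2]$. Conjugation reverses the orientation of complex curves, so
\[
b=[\gamma_1]+[\bar\gamma_1]-[\gamma_2]-[\bar\gamma_2].
\]
Both conics have class $2\ell$, where $\ell$ is the class of a line in $Q_c$. Conjugation exchanges the rulings $\ell_1,\ell_2$ of $Q_2$, so $\bar\gamma_2$ has bidegree $(3,1)$. Thus $b=4(\ell-\ell_1-\ell_2)$ and $\langle c_1(W),b\rangle=4(c-4)$.

The bundle $\mathcal N$ is pulled back from $S=S^2$. Since $c_1(Q_2)$ vanishes on $S$, the degree of $\mathcal N$ on $S$ is $\langle c_1(W),[\gamma_1]-[\gamma_2]\rangle=2c-8$, which is even. A real bundle of rank at least three on $S^2$ with $w_2=0$ is trivial.
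\end{proof}

The union $D\sqcup\sigma(D)$ is defined over $\R$ and is an \'etale double cover of $\Delta$. Let $\nu:W\to Y$ be obtained by pinching $W$ along this cover \cite[Th\'eor\`eme 5.4]{Ferrand}. Thus $\nu$ is finite, $\Delta$ is a closed subvariety of $Y$, and $\nu$ is an isomorphism over $Y\setminus\Delta$. Near a point of $\Delta(\C)$, the space $Y(\C)$ is analytically the union of two transverse $d$-dimensional subspaces of $\C^n$. The variety $Y$ is geometrically irreducible, and
\[
Y(\R)=M_0\sqcup\Delta(\R),\qquad M_0:=\nu(W(\R)).
\]

Consider the ample line bundle $\OO(1,1)$, respectively $\OO(2,1,1)$, on $W$. Its pullback by $\iota$ is the complexification of the bundle $\OO(1)$, respectively $\OO(4,1)$, on $\Delta$. It therefore descends to $Y$ \cite[Th\'eor\`eme 2.2]{Ferrand}, where it is ample because $\nu$ is finite and surjective. So $Y$ is projective. Fix an embedding $Y\subset\PP^N$ with $Y(\R)\subset\R^N$ and $N>2n$, and put $r:=N-n$.

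\begin{lem}\label{lem:model}
There is a smooth map $u:\PP^N(\R)\to\R^r$, lying in the ideal of $Y$ and transverse to $0$, whose zero set is contained in $\R^N$ and is diffeomorphic to
\begin{equation}\label{eq:L}
(M_0\times S^c)\sqcup(\Delta(\R)\times S^{2c}).
\end{equation}
Under this diffeomorphism $M_0$ and $\Delta(\R)$ correspond to $M_0\times\{*\}$ and $\Delta(\R)\times\{*\}$.
\end{lem}
\begin{proof}
Let $K$ be either $M_0$ or $\Delta(\R)$. The Zariski tangent spaces of $Y$ form a vector bundle $\mathcal T\subset K\times\R^N$. It is $TK$ in the first case and is isomorphic to $TK\oplus\mathcal N$ in the second. Since $K$ is a product of spheres, $\mathcal T$ is stably trivial by Lemma \ref{lem:numbers}. Its annihilator has rank $r+c$, respectively $r$. This exceeds $\dim K$, so the annihilator is trivial.

Take the first $r$ members of a frame of the annihilator. By a partition of unity they are the differentials along $K$ of a map $w=(w_1,\dots,w_r)$ lying in the ideal of $Y$. Near $K$ the set $w^{-1}(0)$ is an $n$-dimensional manifold. The normal bundle of $K$ in it is trivial, of rank $a=c$ in the first case and $a=2c$ in the second. After multiplying $w$ by a large constant, we can identify a small neighbourhood of $K$ with
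\[
\{(x,v,w)\in K\times\R^a\times\R^r:|w|<2\}.
\]

Let $\psi:[0,\infty)\to\R$ be smooth, with $\psi=0$ on $[0,1]$, $\psi'>0$ on $(1,\infty)$ and $\psi(2)=1$. Put
\[
u:=\big(w_1,\dots,w_{r-1},\ |w|^2-w_r+\psi(|v|)\big).
\]
Near $K$ the components of $u$ are combinations of the $w_i$. The map $u$ is transverse to $0$. Its zero set is the product of $K$ with the star-shaped sphere
\[
(w_r-\tfrac12)^2+\psi(|v|)=\tfrac14
\]
in $\R^{a}\times\R$, which passes through the origin. The last component of $u$ is positive outside the compact set $\{|v|\leq2,\ |w|\leq1\}$. Do this for both choices of $K$, in disjoint neighbourhoods. Outside the two compact sets, interpolate to the constant $(0,\dots,0,1)$ by a cutoff function. This creates no new zeros.
\end{proof}

Apply Lemma \ref{lem:weierstrass} to $u$, with $m$ large, and take a general $s$ in the resulting open set. Let $X'\subset\PP^N$ be the zero scheme of $s$, and let $X^\circ\subset X'$ be the open set on which the differential of $s$ has rank $r$. Then $X^\circ$ is smooth of dimension $n$ and contains $X'(\R)$. We define $X$ to be a resolution of the closure of $X^\circ$ which is an isomorphism over $X^\circ$. So $X(\R)=X^\circ(\R)\subset\R^N$, and we identify this manifold with \eqref{eq:L}. It contains the submanifolds
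\[
\Sigma:=\{x_0\}\times S^c,\qquad C:=S\times\{t_0\}\times S^{2c},
\]
where $x_0\in M_0$. Put $Y^\circ:=Y\cap X^\circ$, and let $\eta$ be the hyperplane class. It vanishes on $X(\R)$, and $c_1(X^\circ)$ is a multiple of $\eta$.

\begin{lem}\label{lem:lefschetz}
The pair $(\PP^N,X^\circ\setminus Y)$ is $n$-connected, and $Y\setminus Y^\circ$ has dimension at most $d-2$.
\end{lem}
\begin{proof}
For large $m$ the sections of $\II_Y(2m)$ embed $\PP^N\setminus Y$ in a projective space. Hence $X^\circ\setminus Y=X'\setminus Y$ by Bertini's theorem, and $(\PP^N\setminus Y,X'\setminus Y)$ is $n$-connected by Theorem \ref{thm:GM}. So is $(\PP^N,\PP^N\setminus Y)$, because $Y(\C)$ has real codimension $2(N-d)>n$.

On the smooth variety $Y\setminus\Delta$, the differentials of the components of $s$ are $r$ general sections from a space generating the twisted conormal bundle, which has rank $r+c$. They are therefore independent outside a set of codimension at least $c+1$. Finally, $\Delta$ has codimension $c\geq2$ in $Y$.
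\end{proof}

Let $Z\subset X^\circ$ be a closed subvariety of pure dimension $d$. Choose a resolution $\rho:\widetilde Z\to Z$ which is an isomorphism over $Z^\sm$; for $Z=Y^\circ$ we take the restriction of $\nu$. Define $\theta(Z)\in H^{2c+e}(X^\circ;\Z)$ by
\[
\theta(Z):=\begin{cases}[Z]=\rho_*1&\text{if $c$ is even,}\\
\rho_*\big(\rho^*c_1(X^\circ)-c_1(\widetilde Z)\big)&\text{if $c$ is odd.}\end{cases}
\]
The total Steenrod square of $\rho_*1$ is the pushforward of the total Stiefel--Whitney class of the virtual normal bundle of $\rho$, see \cite{AH}. Thus
\begin{equation}\label{eq:Sq}
\theta(Z)\equiv\Sq^e[Z]\pmod 2.
\end{equation}

\begin{lem}\label{lem:period}
The value on $[C]$ of every class in $H^{2c+e}(X^\circ;\Z)$ is a multiple of $\tau$. The value of $\theta(Y^\circ)$ is an odd multiple of $\tau$.
\end{lem}
\begin{proof}
For $\alpha\in H^e(W;\Z)$ write $\nu_*\alpha$ for the pushforward to $X^\circ$ of the restriction of $\alpha$ to $\nu^{-1}(Y^\circ)$. We claim that
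\begin{equation}\label{eq:period}
\langle\nu_*\alpha,[C]\rangle=\pm\langle\alpha,b\rangle.
\end{equation}
The manifold $C$ meets $Y(\C)$ exactly in $S\times\{t_0\}\times\{*\}\subset\Delta(\R)$. At a point $x$ of this set, the complex normal space of $\Delta$ in $X$ is $\mathcal N_x\oplus\overline{\mathcal N}_x$, the summands being tangent to the two branches of $Y$. The space $T_xC$ maps onto its real part $\{(v,\bar v)\}$, which is complementary to each summand. So $\nu$ is transverse to $C$, and $\nu^{-1}(C)$ is the union of $\iota(S\times t_0)$ and its conjugate. These two pieces are oriented by the orientation of $C$ and the complex orientations of the normal bundles of the branches. Conjugation fixes $C$ pointwise and maps one normal bundle antilinearly to the other, which multiplies the orientation by $(-1)^c$. Hence $[\nu^{-1}(C)]=\pm b$, and \eqref{eq:period} follows.

Since $c_1(X^\circ)$ vanishes on $C$, we get $\langle\theta(Y^\circ),[C]\rangle=\pm\langle\kappa,b\rangle$. The second assertion now follows from Lemma \ref{lem:numbers}.

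For the first assertion, note that $2c+e<n$. By Lemma \ref{lem:lefschetz}, every class in $H^{2c+e}(X^\circ;\Z)$ is the sum of a multiple of $\eta^{c+e/2}$ and a class vanishing on $X^\circ\setminus Y$. The former vanishes on $C$. The latter comes from the Borel--Moore group $H^\BM_{2d-e}(Y^\circ;\Z)$. Now $Y^\circ\setminus\Delta$ is an open subset both of $Y^\circ$ and of $W$, and both complements have real dimension at most $2d-4$. So the three varieties have the same group $H^\BM_{2d-e}$. The latter class is therefore of the form $\nu_*\alpha$, and we conclude by \eqref{eq:period} and Lemma \ref{lem:numbers}.
\end{proof}

We can now state the obstruction.

\begin{lem}\label{lem:obstruction}
Let $M\subset X(\R)$ be a nonsingular locus of codimension $c$ with trivial normal bundle, whose intersection number with $\Sigma$ is odd. Then $[C]$ is not in the image of $H_{2c+e}(M;\Z)\to H_{2c+e}(X(\R);\Z)$.
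\end{lem}
\begin{proof}
Write $M=Z^\sm(\R)$ for a closed subvariety $Z\subset X^\circ$ of pure dimension $d$. We compare $Z$ with $Y^\circ$ by means of equivariant cycle classes, for which see also \cite[Section 1]{BW}. Let $G=\{1,\sigma\}$, and let $H_G^*$ denote Borel equivariant cohomology with coefficients in $\Z/2$. The cohomology of $X^\circ$ with support in $Z$ vanishes in degrees below $2c$. So the fundamental class of $Z$ lifts uniquely to an equivariant class with support in $Z$. Let $[Z]_G\in H^{2c}_G(X^\circ)$ be its image, and define $[Y^\circ]_G$ likewise.

As $Y^\circ$ is geometrically irreducible, $[Y^\circ]_G$ generates the kernel of the restriction $H^{2c}_G(X^\circ)\to H^{2c}_G(X^\circ\setminus Y)$. By Lemma \ref{lem:lefschetz}, the cohomology of the pair $(\PP^N,X^\circ\setminus Y)$ vanishes in degrees up to $n$, and hence so does its equivariant cohomology. Since $2c<n$, we obtain
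\begin{equation}\label{eq:equiv}
[Z]_G=\varepsilon[Y^\circ]_G+\xi,
\end{equation}
where $\varepsilon\in\Z/2$ and $\xi$ is restricted from $\PP^N$.

Let $\lambda:H^{2c}_G(X^\circ)\to\Z/2$ be the restriction to
\[
H^{2c}_G(\Sigma)=H^{2c}(BG)\oplus\big(H^c(\Sigma)\otimes H^c(BG)\big),
\]
followed by the projection to the second summand. Since $\Sigma$ is contractible within $\R^N$, we have $\lambda(\xi)=0$. To compute $\lambda([Z]_G)$, move $\Sigma$ in $X(\R)$ so that it is transverse to $M$ and misses $Z(\R)\setminus M$, a semialgebraic set of dimension less than $d$. At a point of $\Sigma\cap M$ the normal space of $Z(\C)$ is $T\Sigma\oplus iT\Sigma$, and $\sigma$ acts on the second summand by $-1$. The point therefore contributes the generator of $H^c(\Sigma)$ times the Euler class of $c$ copies of the sign representation, which generates $H^c(BG)$. Thus $\lambda([Z]_G)$ is the intersection number of $M$ and $\Sigma$, which is $1$. In the same way $\lambda([Y^\circ]_G)=1$, as $M_0$ meets $\Sigma$ once. Hence $\varepsilon=1$.

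Forget the action in \eqref{eq:equiv} and apply $\Sq^e$. By \eqref{eq:Sq},
\[
\theta(Z)=\theta(Y^\circ)+a\,\eta^{c+e/2}+2\zeta
\]
for some $a\in\Z$ and $\zeta\in H^{2c+e}(X^\circ;\Z)$. By Lemma \ref{lem:period}, the number $\langle\theta(Z),[C]\rangle$ is an odd multiple of $\tau$. In particular it is not zero.

On the other hand, near $M$ the set $Z(\C)$ is a complex submanifold, and its normal bundle restricts on $M$ to the complexification $\mathcal E$ of the normal bundle of $M$. The restriction of $\theta(Z)$ to $M$ is $c_c(\mathcal E)$ or $c_1(\mathcal E)c_c(\mathcal E)$. It vanishes because $\mathcal E$ is trivial. So $[C]$ does not come from $M$.
\end{proof}

It remains to find a map all of whose fibres carry $[C]$, in a way that survives uniform perturbations.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Cover $S^c$ by the interiors of two closed caps $A_1,A_2$. Choose a smooth map $\R^c\to S^c$ which sends two disjoint closed discs in the open unit ball diffeomorphically onto $A_1$ and $A_2$. Let $\varphi:S^k\to S^c$ be its composition with a coordinate projection $S^k\to\R^c$. Then $\varphi$ is null-homotopic. Since $k\geq c$, the projection has a smooth section over the open unit ball. So there are closed $c$-dimensional discs $D_1,D_2\subset S^k$ which $\varphi$ maps diffeomorphically onto $A_1,A_2$.

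Define $h:X(\R)\to S^c$ as the projection on $M_0\times S^c$, and by $h(x,t,z):=\varphi(t)$ on $S\times S^k\times S^{2c}$. It is homotopic to a map $h_0$ which equals $h$ on the first component and is constant, with value different from $*$, on the second. The point $*$ is a regular value of $h_0$, and $h_0^{-1}(*)=M_0=(Y^\circ\setminus\Delta)(\R)$ is a nonsingular locus. By Theorem \ref{thm:Kucharz}, $h_0$ is a limit of nice maps, so $h$ is homotopic to a nice map. Also, every regular fibre of $h$ is bordant to $M_0$ in $X(\R)$, so its bordism class is algebraic.

A regular fibre of $h$ has trivial normal bundle and meets $\Sigma$ transversally in one point. As $\varphi$ is onto, it also contains some $S\times\{t\}\times S^{2c}$, so it carries the class $[C]$. The triviality of the normal bundle, the intersection number and the property of carrying $[C]$ are invariant under isotopy. So Lemma \ref{lem:obstruction} completes the proof of (1).

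Finally, choose compact sets $A_i'$ in the interiors of the $A_i$ which still cover $S^c$. Suppose that $f$ is a nice map so close to $h$ that the geodesic homotopy from $h$ to $f$ is defined and keeps the image of the boundary of
\[
P_i:=S\times D_i\times S^{2c}
\]
away from $A_i'$, for $i=1,2$. The set $S^c\setminus f(P(f))$ is open and nonempty, and $f$ is regular on its preimage. By Sard's theorem it contains a common regular value $y$ of $f$, $f|_\Sigma$, $f|_{P_1}$ and $f|_{P_2}$. Then $M:=f^{-1}(y)$ is a nonsingular locus with trivial normal bundle. Its intersection number with $\Sigma$ is the degree of $f|_\Sigma$, which is odd. Choose $i$ with $y\in A_i'$. The maps $f$ and $h$ are homotopic as maps of pairs $(P_i,\partial P_i)\to(S^c,S^c\setminus\{y\})$. Hence the closed oriented manifold $M\cap P_i$ is homologous to $h^{-1}(y)\cap P_i$, which represents $\pm[C]$. This contradicts Lemma \ref{lem:obstruction} and proves (2).
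\end{proof}

\end{document}
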